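\documentclass[12pt, a4paper]{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand\vu{{\bf u}}
\newcommand\vU{{\bf U}}
\newcommand\vv{{\bf v}}
\newcommand\vV{{\bf V}}
\newcommand\vw{{\bf w}}
\newcommand\vb{{\bf b}}
\newcommand\vg{{\bf g}}
\newcommand\vs{{\bf s}}
\newcommand\ve{{\bf e}}
\newcommand\vX{{\bf X}}
\newcommand\vY{{\bf Y}}
\newcommand\vZ{{\bf Z}}
\newcommand\R{\mathbb{R}}
\newcommand\cL{\mathcal{L}}
\newcommand\cH{\mathcal{H}}
\newcommand\cC{\mathcal{C}}
\newcommand\cU{\mathcal{U}}

\newcommand\Proof{\noindent {\bf Proof : }}
\newcommand\Endproof{\hfill $\diamond$\medskip}

\begin{document}

\title{Stationary solutions for Navier--Stokes equations with energy supplied from infinity.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth stationary solutions of the 3D Navier--Stokes equations which vanish at infinity and whose Dirichlet integral is finite but arbitrarily large, while the force $\nabla\cdot\mathbb{F}$ has a tensor $\mathbb{F}$ which is arbitrarily small in $L^2$, or in any $H^k$. These solutions belong to $L^2((1+|x|)^{-2}dx)$, and almost all the energy they dissipate comes from infinity. It follows that the energy equality, the energy inequality and Leray's a priori estimate all fail in the class of solutions with finite Dirichlet integral, in the whole space and in exterior domains.
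\end{abstract}

\section{Introduction.}

Fern\'andez-Dalgo and Lemari\'e-Rieusset \cite{FL20} proved that the Navier--Stokes equations have a global weak solution for every divergence-free initial velocity in
$$L^2_{w_\gamma}=L^2\big(\R^3,(1+|x|)^{-\gamma}dx\big),\qquad 0<\gamma\leq 2 .$$
Bradshaw, Kukavica and Tsai \cite{BKT22} then treated data whose energy in $B(0,R)$ is $o(R^2)$. Both proofs bound the energy which enters a large ball during a finite time. They do not tell whether the fluid at infinity can feed the flow at a constant rate for ever.

For stationary flows, this question goes back to the work of Leray in 1933 \cite{Le33}. Let $\mathbb{F}\in L^2(\R^3)$. A {\it D-solution} of
\begin{equation*} (SNS) \left\{ \begin{matrix} -\Delta \vu+\nabla\cdot(\vu\otimes\vu)+\nabla p=\nabla\cdot\mathbb{F} \cr\cr \nabla\cdot\vu=0 \end{matrix}\right.\end{equation*}
is a solution with $\vu\in L^6(\R^3)$ and $\nabla\vu\in L^2(\R^3)$. By Hardy's inequality, it belongs to the limiting space $L^2_{w_2}$. The energy it receives from infinity per unit time is the dissipation minus the power of the force :
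$$ \mathcal{E}(\vu,\mathbb{F})=\int|\nabla\vu|^2\,dx+\sum_{i,j}\int F_{i,j}\,\partial_iu_j\,dx .$$
Leray's method provides one D-solution such that $\mathcal{E}(\vu,\mathbb{F})\leq 0$, and hence
\begin{equation}\label{apriori} \|\nabla\vu\|_2\leq\|\mathbb{F}\|_2 .\end{equation}
To our knowledge, it was not known whether every D-solution satisfies the energy equality $\mathcal{E}=0$, or the inequality $\mathcal{E}\leq 0$, or any bound like (\ref{apriori}).

The case $\mathbb{F}=0$ is the Liouville problem for D-solutions. Galdi \cite[Theorem X.9.5]{Ga11} solved it under the assumption $\vu\in L^{9/2}$, by an argument which gives $\mathcal{E}=0$ for any $\mathbb{F}\in L^2$. Other sufficient conditions were found by Chae and Wolf \cite{CW16}, Seregin \cite{Se16}, Kozono, Terasawa and Wakasugi \cite{KTW17}, and Chamorro, Jarr\'in and Lemari\'e-Rieusset \cite{CJL21}. Axisymmetric flows without swirl are treated in \cite{KNSS09,KPR15}. For the evolution problem, Cheskidov and Luo \cite{CL21} violated the energy balance by a cascade to small scales, with forces slightly outside the energy class.

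We show that, for forces in the natural class, all three questions have a negative answer. No bound of $\|\nabla\vu\|_2$ in terms of $\|\mathbb{F}\|_2$ can hold :

\begin{theorem}\label{main} Let $\epsilon>0$ and $k\in\mathbb{N}$. There exist a smooth tensor $\mathbb{F}$ and a smooth axisymmetric D-solution $\vu$ of $(SNS)$ on $\R^3$ such that :
\begin{itemize}
\item[$\bullet$] $|\vu(x)|\leq C(1+|x|)^{-51/100}$ for some constant $C$
\item[$\bullet$] the pressure is $p=\sum_{i,j}\mathcal{R}_i\mathcal{R}_j(u_iu_j-F_{i,j})$, where $\mathcal{R}_i=\partial_i/\sqrt{-\Delta}$
\item[$\bullet$] the force is small and the dissipation is large :
$$ \|\mathbb{F}\|_{H^k}\leq\epsilon \qquad\text{and}\qquad \frac1\epsilon\leq\|\nabla\vu\|_2<+\infty .$$
\end{itemize}
\end{theorem}

We do not reach $\mathbb{F}=0$, and we claim no decay of $\mathbb{F}$ beyond what is stated. The Liouville problem itself is therefore not settled here. Theorem \ref{main} shows that it cannot be solved by any estimate which tolerates a small error in $\dot H^{-1}$. Further consequences are given in Section \ref{appl}.

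\medskip

The energy is carried by an explicit stationary Euler flow, which is discretely self-similar outside a ball. Below, $\varphi$ is the angle around the $x_3$-axis.

\begin{theorem}\label{beltrami} Let $\alpha=51/100$. There exist $R_0>0$, $\lambda>1$ and an axisymmetric, divergence-free, Lipschitz vector field
$$\vb=\nabla\psi\wedge\nabla\varphi+\kappa\,\psi\,\nabla\varphi$$
such that :
\begin{itemize}
\item[$\bullet$] $\nabla\wedge\vb=\kappa\,\vb$, where $\kappa$ is constant on $\Omega_0=B(0,R_0)$ and on each shell $\Omega_j=\{\lambda^{j-1}R_0<|x|<\lambda^jR_0\}$, $j\geq1$
\item[$\bullet$] $\vb(\lambda x)=-\lambda^{-\alpha}\vb(x)$ for $|x|\geq R_0$, so that $\nabla\vb\in L^2$
\item[$\bullet$] for small $t>0$, the set $\Omega_0\cap\{\psi=t\}$ meets a meridian half-plane along a single closed curve $\cC_t$, on which $\nabla\psi\neq0$.
\end{itemize}
\end{theorem}

We orient $\cC_t$ by the meridional part $\vb_m=\nabla\psi\wedge\nabla\varphi$ of $\vb$, and we write
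$$\cU_q=\Omega_0\cap\{0<\psi<q\},\qquad \cL\vw=\nabla\cdot(\vb\otimes\vw+\vw\otimes\vb).$$
If $\vw$ is divergence-free and decays fast, then $\int\cL\vw\cdot\vb\,dx=0$. Such a field cannot balance a force which does work on $\vb$. The key point of the paper is that slowly decaying fields can. We call $\vw$ {\it admissible} if it is axisymmetric and divergence-free, with $\nabla\vw\in L^2$ and $(1+|x|)^{5/6}\vw\in L^\infty$. We write $\|\cdot\|_*$ for the $\dot H^{-1}$ norm modulo gradients.

\begin{theorem}\label{supply} There exist $q_0>0$ and $C_0>0$ with the following property. Let $0<q\leq q_0$, and let $\vX$ be a smooth axisymmetric vector field, orthogonal to $\nabla\varphi$ and compactly supported in $\cU_q$. Let $H(t)=\oint_{\cC_t}\vX\cdot d{\bf l}$. Then, for every $\eta>0$, there is an admissible field $\vw$ such that
$$ \|\cL\vw+\vX\|_*\leq C_0\sqrt q\int_0^q|H(t)|\,dt+\eta .$$
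\end{theorem}

The power of $\vX$ is $\int\vX\cdot\vb\,dx=2\pi\int H\,dt$, so the gain lies in the factor $\sqrt q$. To prove Theorem \ref{main}, we take for $\vX$ the mean force exerted by an oscillating field, which is amplified near a stagnation point of $\vb$ and then damped by viscosity.

Several ingredients are borrowed. In $\Omega_0$, $\vb$ is a spherical vortex of Hicks \cite{Hi99} and Moffatt \cite{Mo69}, and the matching of Beltrami fields across concentric spheres goes back to Chandrasekhar \cite{Ch56}. The reduction to $\R^5$ is that of Ni \cite{Ni80}. The thin layers of Section \ref{transport} are modelled on those which enhance the diffusion of a scalar in a cellular flow \cite{Ch79,FP94}; here the scalar is the head pressure. Section \ref{waves} uses geometric optics in the manner of \cite{LH91}. Putting the viscous term of a large Euler flow into the force is a familiar device, used for instance in \cite{ABC22}.

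\section*{Notations.}

We write $\rho=|x|$, $z=x_3=\rho\cos\theta$ and $r=\rho\sin\theta$, so that $\nabla\varphi=\ve_\varphi/r$. An axisymmetric function $\phi(r,z)$ is also viewed as a function on $\R^5=\R^4\times\R$, radial in the first four variables. Its Laplacian on $\R^5$ is $\Delta_5\phi=\partial_r^2\phi+\frac3r\partial_r\phi+\partial_z^2\phi$. The divergence of a tensor is $(\nabla\cdot\mathbb{F})_j=\sum_i\partial_iF_{i,j}$.

For a vector distribution $\vg$ on $\R^3$, we define
$$\|\vg\|_*=\sup\{\langle\vg,\Phi\rangle\ :\ \Phi\in\mathcal{D}(\R^3)^3,\ \nabla\cdot\Phi=0,\ \|\nabla\Phi\|_2\leq1\}.$$
We shall use the following standard facts.
\begin{itemize}
\item[$\bullet$] $\|\nabla p\|_*=0$, $\|\nabla\cdot\mathbb{G}\|_*\leq\|\mathbb{G}\|_2$ and $\|\nabla\wedge\vY\|_*\leq\|\vY\|_2$.
\item[$\bullet$] If $\|\vg\|_*<+\infty$, then $\vg=\nabla\cdot\mathbb{G}-\nabla p$ with $\|\mathbb{G}\|_2=\|\vg\|_*$ (theorems of Riesz and de Rham).
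\item[$\bullet$] If $\vg_n$ tends weakly to $0$ in $L^2$, with supports in a fixed compact set, then $\|\vg_n\|_*\to0$ (Rellich's theorem).
\end{itemize}

\section{The Beltrami field.}

Let $\kappa$ be a bounded radial function. To an axisymmetric function $\phi$ we associate the divergence-free field
\begin{equation}\label{defV}\begin{split}
\vV[\phi]&=\nabla(r^2\phi)\wedge\nabla\varphi+\kappa\, r^2\phi\,\nabla\varphi\\
&=-r\partial_z\phi\ \ve_r+(2\phi+r\partial_r\phi)\,\ve_z+\kappa\,r\phi\ \ve_\varphi .
\end{split}\end{equation}
The curl of $\nabla(r^2\phi)\wedge\nabla\varphi$ is $-r^2\Delta_5\phi\,\nabla\varphi$. Hence, on any open set where $\kappa$ is constant,
\begin{equation}\label{curlV}
\nabla\wedge\vV[\phi]=\kappa\,\vV[\phi]+r^2(\cH\phi)\,\nabla\varphi,\qquad\text{where }\cH=-\Delta_5-\kappa^2 .
\end{equation}
We look for a radial solution of $\cH\phi=0$. Let $\vartheta(t)=t-\arctan t$. The solutions of $y''+(1-2t^{-2})y=0$ on $(0,+\infty)$ are the multiples of the functions
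\begin{equation}\label{bessel} y(t)=\sqrt{1+t^{-2}}\ \sin(\vartheta(t)-c),\qquad c\in\R .\end{equation}
At a zero of (\ref{bessel}), we have $|y'(t)|=t/\sqrt{1+t^2}$. We define $R_0$ by $\vartheta(R_0)=\pi$.

\begin{lemma}[Choice of the shells]\label{shells} There exist $t_1\in(0,\frac14)$ and $t_2$ such that $\frac{22}5<R_0<t_2<\frac92$ and, with $\lambda=t_2/t_1>17$,
$$\vartheta(t_2)=\vartheta(t_1)+\pi,\qquad \frac{1+t_2^2}{1+t_1^2}=\lambda^{2\alpha}.$$
\end{lemma}

\Proof The function $\vartheta$ is increasing. From $\vartheta(t)=t-\frac\pi2+\arctan\frac1t$ and $t-\frac{t^3}3\leq\arctan t\leq t$, we get
$$\vartheta(22/5)<\pi,\qquad \vartheta(9/2)>\pi+0.006,\qquad\vartheta(1/4)\leq 1/192<0.006 .$$
Thus, for $0<t_1\leq\frac14$, the first equation defines $t_2\in(R_0,\frac92)$ as a continuous function of $t_1$. Define $\beta(t_1)$ by $\lambda^{2\beta}=(1+t_2^2)/(1+t_1^2)$. When $t_1\to0$, we have $\lambda\to+\infty$ and $\beta\to0$. When $t_1=\frac14$, we have $\lambda<18$ and
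$$\lambda^{2\beta-1}=\frac{t_2+1/t_2}{t_1+1/t_1}>\frac{4.6}{4.25}>18^{1/50},$$
so that $\beta>\alpha$. Hence $\beta=\alpha$ for some intermediate value of $t_1$.\Endproof

\subsection*{Proof of Theorem \ref{beltrami}.}

Let $R_j=\lambda^jR_0$ and $S_j=\{\rho=R_j\}$. From now on,
$$\kappa=1\ \text{ on }\Omega_0,\qquad\kappa=t_2/R_j\ \text{ on }\Omega_j\quad(j\geq1).$$
Thus $\kappa\rho$ runs over $(t_1,t_2)$ in each shell. Let $f$ be the $C^1$ solution of
$$f''+(\kappa^2-2\rho^{-2})f=0,\qquad f(\rho)=\frac{\sin\rho}\rho-\cos\rho\ \text{ for }0<\rho\leq R_0 .$$
On $(0,R_0]$, this is (\ref{bessel}) with $c=0$. By (\ref{bessel}), Lemma \ref{shells} and induction on $j$, the function $f$ vanishes at each $R_j$, has the sign $(-1)^j$ in $\Omega_j$, and satisfies
$$\frac{f'(R_j)}{f'(R_{j-1})}=-\frac{t_2}{t_1}\sqrt{\frac{1+t_1^2}{1+t_2^2}}=-\lambda^{1-\alpha}.$$
By uniqueness for the differential equation,
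\begin{equation}\label{dss} f(\lambda\rho)=-\lambda^{2-\alpha}f(\rho)\qquad\text{for }\rho\geq R_0 .\end{equation}
We define
$$\phi_0=f(\rho)/\rho^2,\qquad\psi=r^2\phi_0=f(\rho)\sin^2\theta,\qquad\vb=\vV[\phi_0].$$
The function $\phi_0$ is smooth in $\Omega_0$, its gradient is Lipschitz, and $\cH\phi_0=0$. The function $\kappa\phi_0$ is Lipschitz as well, since $\phi_0$ vanishes where $\kappa$ jumps. Hence $\vb$ is Lipschitz, and (\ref{curlV}) gives $\nabla\wedge\vb=\kappa\vb$. In particular,
\begin{equation}\label{euler}\nabla\cdot(\vb\otimes\vb)=\nabla(|\vb|^2/2).\end{equation}
The self-similarity of $\vb$ follows from (\ref{dss}). It gives $|\vb|\leq C(1+\rho)^{-\alpha}$ and $\int_{\Omega_j}|\nabla\vb|^2dx\leq CR_j^{1-2\alpha}$, which is summable.

Finally, on $(0,R_0)$ we have $f>0$ and $f''=(2\rho^{-2}-1)f$. Thus $f'$ starts from $0$, increases, and then decreases to a negative value, so that $f$ has exactly one critical point there. For $0<t<\max_{[0,R_0]}f$, the equation $\sin^2\theta=t/f(\rho)$ then defines a single closed curve, on which $\nabla\psi\neq0$.\Endproof

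We parametrize $\cC_t$ by the time $\tau$ of the flow of $\vb_m$. As $|\vb_m|=|\nabla\psi|/r$, we have, for every continuous axisymmetric function $g$ with compact support in $\cU_q$,
\begin{equation}\label{coarea}\int g\,dx=2\pi\int_0^q\oint_{\cC_t}g\,d\tau\,dt .\end{equation}

\section{The linearized problem.}

\subsection{A Schr\"odinger operator on $\R^5$.}

Let $s=\ln\rho$ and $W(s)=\kappa^2\rho^2$. The function $W$ is bounded, and it has period $\ln\lambda$ for $s>\ln R_0$.

\begin{lemma}\label{hardy} For $g\in H^1(\R)$, we have $\int Wg^2\,ds\leq\int (g')^2\,ds+11\int g^2\,ds$.
\end{lemma}

\Proof The set $\{W>9\}$ is a union of intervals $I_j$, where $I_j$ ends at $\ln R_j$ and has length at most $\ln\frac32$. Moreover,
$$\int_{I_j}(W-9)\,ds\leq\int_3^{9/2}(t^2-9)\,\frac{dt}t=\frac{45}8-9\ln\frac32<2 .$$
For every $s$, we have
$$2g(s)^2\leq\int_{s-1}^{s+1}\big(g^2+2|gg'|\big)\leq\int_{s-1}^{s+1}\big(2g^2+(g')^2\big).$$
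Hence $\int_{I_j}(W-9)g^2$ is at most the integral of $2g^2+(g')^2$ over $I_j+[-1,1]$. These intervals are disjoint, since $2+\ln\frac32<\ln17$. We conclude by summing over $j$.\Endproof

\begin{lemma}\label{schrod} Let $\zeta$ be an axisymmetric function which vanishes near the origin and satisfies $|\zeta|\leq C(1+\rho)^{-29/10}$. Then $\cH\phi=\zeta$ has an axisymmetric solution $\phi\in C^1\cap H^2_{\rm loc}(\R^5)$ such that, for another constant $C$ and all $R\geq1$,
\begin{equation}\label{decayphi}|\phi|+(1+\rho)|\nabla\phi|\leq C(1+\rho)^{-5/6},\qquad\int_{\{y\in\R^5,\ R<|y|<2R\}}|\nabla^2\phi|^2\,dy\leq CR^{-2/3}.\end{equation}
\end{lemma}

\Proof With $\phi=\rho^{-3/2}g$ and $h=\rho^{7/2}\zeta$, the equation becomes
$$-\partial_s^2g-\Delta_{S^4}g+\big(\tfrac94-W\big)g=h\qquad\text{on }\R\times S^4 .$$
We write $h=h_0(s)+h_1(s)\cos\theta+h_2$, where $h_2(s,\cdot)$ is orthogonal to the spherical harmonics of degrees $0$ and $1$. Each $h_l$ vanishes near $s=-\infty$ and is $O(e^{3s/5})$.

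{\it Degrees at least $2$.} On these harmonics, $-\Delta_{S^4}\geq10$. We set $g_2=e^{2s/3}\tilde g$. The bilinear form of the equation for $\tilde g$ is bounded on $H^1(\R\times S^4)$. By Lemma \ref{hardy}, its value at $(\tilde g,\tilde g)$ is
$$\iint|\partial_s\tilde g|^2+|\nabla_{S^4}\tilde g|^2+\big(\tfrac94-\tfrac49-W\big)\tilde g^2\ \geq\ \big(10+\tfrac94-\tfrac49-11\big)\|\tilde g\|_2^2 .$$
The last constant is positive and $W$ is bounded, so the form is coercive for the $H^1$ norm on this subspace. Since $e^{-2s/3}h_2\in L^2$, the Lax--Milgram theorem gives an axisymmetric solution $\tilde g\in H^1(\R\times S^4)$. For $\phi_2=\rho^{-5/6}\tilde g$, both $\nabla\phi_2$ and $\phi_2/\rho$ are square integrable near the origin of $\R^5$. Hence the equation for $\phi_2$ holds across the origin.

{\it Degrees $l=0$ and $l=1$.} We must solve $-g_l''+((l+\frac32)^2-W)g_l=h_l$. The homogeneous equations have the solutions
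$$y_0=\rho^{3/2}\phi_0(\rho)\qquad\text{and}\qquad y_1=\rho^{3/2}\phi_0'(\rho).$$
Indeed, $\cH\partial_z\phi_0=0$ in each $\Omega_j$, and $y_1$ is $C^1$ because $\phi_0''=-4\phi_0'/\rho-\kappa^2\phi_0$ is continuous. By (\ref{dss}), $y_l$ is a Floquet solution for $s\geq\ln R_0$, with multiplier $-\lambda^{\sigma_l}$, where $\sigma_0=\frac{99}{100}$ and $\sigma_1=-\frac1{100}$. As the Wronskian is constant, there is a second solution $\tilde y_l$ with multiplier $-\lambda^{-\sigma_l}$, which we normalize by $y_l'\tilde y_l-y_l\tilde y_l'=1$. We take
$$g_0=\tilde y_0\int_{-\infty}^sy_0h_0+y_0\int_s^{+\infty}\tilde y_0h_0,\qquad g_1=\tilde y_1\int_{-\infty}^sy_1h_1-y_1\int_{-\infty}^s\tilde y_1h_1 .$$
Since $\frac1{100}<\frac35<\frac{99}{100}$, both functions are $O(e^{3s/5})$ at $+\infty$. Near $-\infty$, $g_1$ vanishes and $g_0$ is a multiple of $y_0$. Their contribution to $\phi$ is thus smooth at the origin.

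We have found a weak solution $\phi=\rho^{-3/2}(g_0+g_1\cos\theta+g_2)$ whose quadratic mean on $\{R/2<\rho<4R\}$ is $O(R^{-5/6})$ for $R\geq1$. On this set, $R^2\kappa^2\leq C$ and $R^2|\zeta|\leq CR^{-9/10}$. We rescale it to unit size and apply the interior $W^{2,p}$ estimates for the Laplacian \cite[Chapter 9]{GT}, up to some $p>5$. We do the same on a ball centered at the origin. This gives (\ref{decayphi}).\Endproof

\subsection{Forces normal to the stream surfaces.}

\begin{lemma}\label{identity} If $\phi\in C^1\cap H^2_{\rm loc}(\R^5)$ is axisymmetric, then, in $\mathcal{D}'(\R^3)$,
$$\cL\vV[\phi]=(\cH\phi)\,\nabla\psi+\nabla(\vb\cdot\vV[\phi]).$$
\end{lemma}

\Proof Let $\vV=\vV[\phi]$. Its meridional part $\vV_m$ is continuous, and
\begin{equation}\label{gradV}|\nabla\vV_m|\leq C\big(|\nabla\phi|+r|\nabla^2\phi|\big).\end{equation}
On axisymmetric functions, the measure $r^2dx$ is a multiple of the Lebesgue measure of $\R^5$. Thus $\vV\in H^1(\Omega_j)$ for each $j$. In $\Omega_j$, we have
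$$\cL\vV-\nabla(\vb\cdot\vV)=(\nabla\wedge\vV)\wedge\vb+(\nabla\wedge\vb)\wedge\vV=(\nabla\wedge\vV-\kappa\vV)\wedge\vb .$$
By (\ref{curlV}), this is equal to $r^2(\cH\phi)\nabla\varphi\wedge\vb=(\cH\phi)\nabla\psi$.

Across $S_j$, only the component of $\vV$ along $\ve_\varphi$ may jump, and $\vb$ is parallel to $\ve_\theta$. Hence $\vb\cdot\vV$ and $(\vb\cdot\ve_\rho)\vV+(\vV\cdot\ve_\rho)\vb$ are continuous, and no surface term appears.\Endproof

\begin{corollary}\label{normal} Let $\zeta$ be as in Lemma \ref{schrod}, and let $\eta>0$. There is an admissible field $\vw$ such that $\|\cL\vw-\zeta\nabla\psi\|_*\leq\eta$.
\end{corollary}

\Proof Let $\phi$ be given by Lemma \ref{schrod}. We only have to remove the jumps of $\vV[\phi]$. For $0<d<1$, let $\tilde\kappa$ be the continuous function of $\rho$ which is affine on each interval $[R_j,R_j+dR_j^{1/2}]$ and equal to $\kappa$ elsewhere. We set
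$$\vw=\vV[\phi]+(\tilde\kappa-\kappa)\,r\phi\ \ve_\varphi .$$
This field is divergence-free and $O((1+\rho)^{-5/6})$. The $j$-th transition zone has volume $O(dR_j^{5/2})$, and $|\nabla\tilde\kappa|\leq Cd^{-1}R_j^{-3/2}$ there. By (\ref{decayphi}) and (\ref{gradV}),
$$\|\nabla\vw\|_2^2\leq C\sum_j\big(R_j^{-2/3}+d^{-1}R_j^{-1/6}\big)<+\infty .$$
By Lemma \ref{identity},
$$\|\cL\vw-\zeta\nabla\psi\|_*^2\leq4\int|\vb|^2\,|\vw-\vV[\phi]|^2\,dx\leq Cd\sum_jR_j^{\frac52-\frac53-2\alpha}.$$
The series converges, and we take $d$ small.\Endproof

\section{Transport of energy from infinity.}\label{transport}

\subsection{Thin layers.}

We fix a smooth function $\chi(\theta)$, equal to $0$ for $\theta\leq\pi/3$ and to $1$ for $\theta\geq2\pi/3$. Its gradient is supported in $\Sigma=\{\pi/3\leq\theta\leq2\pi/3\}$. The zeros $R_j$ of $f$ are simple. By (\ref{dss}), there are $\delta_0\in(0,\frac12)$ and $c_0>0$ such that the disjoint shells $N_j=\{|\rho-R_j|<\delta_0R_j\}$, $j\geq0$, satisfy
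\begin{equation}\label{simple}\begin{split}&|f'|\geq c_0R_j^{1-\alpha}\quad\text{on }N_j,\\ &|\psi|>c_0\,\rho^{2-\alpha}\quad\text{on }(\Sigma\cap\{\rho\geq1\})\setminus\textstyle\bigcup_jN_j .\end{split}\end{equation}
Let $\vs_j$ be the vector measure with density $\nabla\chi/|\nabla\psi|$ with respect to the surface measure of $S_j$.

\begin{lemma}\label{layer} Let $H$ be a bounded function supported in $[-Q,Q]$, where $Q\leq\frac14c_0R_j^{2-\alpha}$. Then, with $C$ independent of $j$, $Q$ and $H$,
$$\Big\|1_{N_j}H(\psi)\nabla\chi-\Big(\int H\,dt\Big)\vs_j\Big\|_*\leq C\,\|H\|_1\,Q^{1/2}R_j^{\frac32(\alpha-1)}.$$
\end{lemma}

\Proof By (\ref{simple}), for $|t|\leq Q$, each ray of $\Sigma$ meets $N_j\cap\{\psi=t\}$ at exactly one point. Its radius $\rho(t,\theta)$ satisfies $|\rho(t,\theta)-R_j|\leq CQR_j^{\alpha-1}$. Let $\Phi$ be a test field and $\Psi=\rho\,\Phi\cdot\ve_\theta/|f'(\rho)|$. Taking $\psi$ as the variable on each ray, we find
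$$\int_{N_j}H(\psi)\nabla\chi\cdot\Phi\,dx=\int H(t)I(t)\,dt,\qquad I(t)=\iint\frac{\chi'(\theta)}{\sin\theta}\,\Psi(\rho(t,\theta),\theta,\varphi)\,d\theta\,d\varphi,$$
and $I(0)=\langle\vs_j,\Phi\rangle$. On $N_j$, the function $f'$ is Lipschitz with $|f''|\leq CR_j^{-\alpha}$, so that $|\partial_\rho\Psi|\leq CR_j^\alpha(|\nabla\Phi|+|\Phi|/\rho)$. The Cauchy--Schwarz inequality gives
$$|I(t)-I(0)|\leq C\,(QR_j^{\alpha-1})^{1/2}\,R_j^{\alpha-1}\big(\|\nabla\Phi\|_2+\|\Phi/\rho\|_2\big),$$
and Hardy's inequality ends the proof.\Endproof

\subsection{Proof of Theorem \ref{supply}.}

We choose $q_0<\max_{[0,R_0]}f$ such that $\lambda^2q_0\leq c_0/4$.

\medskip\noindent{\it Step 1 : moving the force to $S_0$.} The function $H$ is smooth and compactly supported in $(0,q)$. By (\ref{simple}), the field $\vY=1_{N_0}H(\psi)\nabla\chi$ is smooth and compactly supported in $\cU_q$. Each curve $\cC_t$, $0<t<q$, crosses $N_0\cap\Sigma$ exactly once, in the direction of increasing $\theta$. Hence $\vX-\vY$ has zero circulation along every $\cC_t$.

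We integrate $\vX-\vY$ along these curves, starting from their point in $N_0\cap\{\theta=\pi/2\}$. This defines a smooth axisymmetric function $\Pi$, compactly supported in $\cU_q$, such that $\vX-\vY-\nabla\Pi$ is orthogonal to $\vb_m$. This field is also orthogonal to $\ve_\varphi$. Therefore
$$\vX=\vY+\nabla\Pi+\zeta_0\nabla\psi,$$
where $\zeta_0$ is smooth and compactly supported in $\cU_q$. With $P=\int H\,dt$, Lemma \ref{layer} gives
\begin{equation}\label{step1}\|\vX-\zeta_0\nabla\psi-P\vs_0\|_*\leq C\sqrt q\,\|H\|_1 .\end{equation}

\medskip\noindent{\it Step 2 : moving it from $S_{j-1}$ to $S_j$.} We fix a non-negative $G\in\mathcal{D}((0,1))$ with $\int G\,dt=1$. For $j\geq1$, we define
$$Q_j=q\,R_j^{29/20},\qquad G_j(t)=\frac1{Q_j}\,G\Big(\frac{(-1)^jt}{Q_j}\Big),\qquad\vZ_j=1_{\Omega_j}G_j(\psi)\nabla\chi .$$
The function $1_{\Omega_j}G_j(\psi)$ is smooth, since $\psi$ vanishes on the boundary of $\Omega_j$. Thus
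$$\vZ_j=\nabla\big(1_{\Omega_j}G_j(\psi)\chi\big)+\zeta_j\nabla\psi,\qquad\zeta_j=-1_{\Omega_j}\,\chi\,G_j'(\psi),$$
and $|\zeta_j|\leq Cq^{-2}R_j^{-29/10}$.

We have $Q_j\leq\frac14c_0R_{j-1}^{2-\alpha}$, so by (\ref{simple}) $\vZ_j$ is supported in $N_{j-1}\cup N_j$. In these two shells, $\psi$ has the sign $(-1)^j$ only inside $\Omega_j$. Hence
$$\vZ_j=1_{N_{j-1}}G_j(\psi)\nabla\chi+1_{N_j}G_j(\psi)\nabla\chi .$$
We apply Lemma \ref{layer} to both terms. As $\frac{29}{40}+\frac32(\alpha-1)=-\frac1{100}$, we get
\begin{equation}\label{step2}\|\zeta_j\nabla\psi-\vs_{j-1}-\vs_j\|_*\leq C\sqrt q\ R_j^{-1/100}.\end{equation}

\medskip\noindent{\it Step 3 : summation.} We have $\sum_{j=1}^n(-1)^{j-1}(\vs_{j-1}+\vs_j)=\vs_0+(-1)^{n-1}\vs_n$. A given test field vanishes on $S_n$ for large $n$, and the right-hand side of (\ref{step2}) is summable. Thus
$$\Big\|\sum_{j\geq1}(-1)^{j-1}\zeta_j\nabla\psi-\vs_0\Big\|_*\leq C\sqrt q .$$
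Let $\zeta=\zeta_0+P\sum_{j\geq1}(-1)^{j-1}\zeta_j$. By (\ref{step1}), $\|\vX-\zeta\nabla\psi\|_*\leq C_0\sqrt q\,\|H\|_1$, where $C_0$ depends neither on $q$ nor on $\vX$. The function $-\zeta$ satisfies the assumptions of Lemma \ref{schrod}, and Corollary \ref{normal} provides $\vw$.\Endproof

\section{Dissipation by an oscillating field.}\label{waves}

We now build a field whose vorticity is close to $r\,a\sin(\mu\psi)\,\ve_\varphi$, for a large frequency $\mu$ and the viscosity $\nu=1/(q\mu^2)$. Transport and viscous damping of the amplitude $a$ are described by the operator
$$T_qa=a+q\,\frac{\vb_m\cdot\nabla a}{|\nabla\psi|^2}.$$

\subsection{The amplitude.}

\begin{lemma}[Amplification]\label{ampli} Let $\eta>0$. For every small enough $q>0$, there is a smooth axisymmetric function $a\not\equiv0$, compactly supported in $\cU_{2q}$, such that
$$\|r\,T_qa\|_2\leq\eta\,\|r\,a\|_2 .$$
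\end{lemma}

\Proof We first work on the single curve $\cC_q$. We fix a smooth radial function $E\geq0$, supported in $\{\rho<1\}$, with $E(0)=1$. Let $a_q$ be the unique periodic solution on $\cC_q$ of
$$q\,\frac{da_q}{d\tau}=|\nabla\psi|^2(E-a_q).$$
It is non-negative, and $T_qa_q=E$.

Let $1<z_1<R_0$. Recall that $\psi=r^2\phi_0(\rho)$, with $\phi_0>0$ on $[0,R_0)$. For small $q$, the curve $\cC_q$ contains an arc close to the axis, which is a graph over $-1\leq z\leq z_1$ and contains $\cC_q\cap\{\rho<1\}$. Uniformly on this arc, as $q\to0$,
$$r^2\sim\frac q{\phi_0(|z|)},\qquad\frac{dz}{d\tau}\sim2\phi_0(|z|),\qquad|\nabla\psi|^2\sim4q\,\phi_0(|z|).$$
Hence $r^2d\tau\sim q\,dz/(2\phi_0^2)$ and $\frac{da_q}{dz}=(2+o(1))(E-a_q)$. Since $a_q\geq0$ at $z=-1$, we find, uniformly for $1\leq z\leq z_1$,
$$a_q(z)\geq c_1-o(1),\qquad c_1=2e^{-2(R_0+1)}\int_{-1}^1E(|y|)\,dy>0 .$$
It follows that
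$$\limsup_{q\to0}\frac1q\oint_{\cC_q}r^2E^2\,d\tau<+\infty,\qquad\liminf_{q\to0}\frac1q\oint_{\cC_q}r^2a_q^2\,d\tau\geq\frac{c_1^2}2\int_1^{z_1}\frac{dz}{\phi_0(z)^2}.$$
The last integral tends to $+\infty$ as $z_1\to R_0$, because $\phi_0$ is Lipschitz and vanishes at $R_0$. Thus, for all small $q$,
\begin{equation}\label{ratio}\oint_{\cC_q}r^2(T_qa_q)^2\,d\tau<\eta^2\oint_{\cC_q}r^2a_q^2\,d\tau .\end{equation}

We extend $a_q$ smoothly to a neighbourhood of $\cC_q$ and set $a=a_q\,G((\psi-q)/\delta)$ there, with $G$ as above and $\delta$ small. The operator $T_q$ commutes with multiplication by functions of $\psi$. By (\ref{coarea}), as $\delta\to0$, the quotient $\|rT_qa\|_2^2/\|ra\|_2^2$ tends to the quotient of the two integrals in (\ref{ratio}).\Endproof

\subsection{The oscillating field.}

\begin{lemma}\label{wkb} Let $0<2q\leq q_0$, and let $a$ be a smooth axisymmetric function, compactly supported in $\cU_{2q}$. For $\mu\geq1$, define
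$$\nu=\frac1{q\mu^2},\qquad\vv_\mu=\vV\Big[\frac{a\,\sin(\mu\psi)}{\mu^2|\nabla\psi|^2}\Big],\qquad\vX=\frac q2\,(\vb_m\cdot\nabla)\Big(\frac{a^2}{|\vb_m|^4}\,\vb_m\Big).$$
Then, as $\mu\to+\infty$ :
\begin{itemize}
\item[(i)] $\|\vv_\mu\|_\infty\to0$ and $\|\nabla\vv_\mu\|_2\to\|ra\|_2/\sqrt2$
\item[(ii)] $\limsup\|-\Delta\vv_\mu+\nu^{-1}\cL\vv_\mu\|_*\leq\|r\,T_qa\|_2$
\item[(iii)] $\|\nu^{-1}\nabla\cdot(\vv_\mu\otimes\vv_\mu)-\vX\|_*\to0$.
\end{itemize}
Moreover, the circulation $H(t)$ of $\vX$ along $\cC_t$ satisfies
\begin{equation}\label{power}4\pi\|H\|_1\leq\|ra\|_2\big(\|ra\|_2+\|r\,T_qa\|_2\big).\end{equation}
\end{lemma}

\Proof All the coefficients below are smooth, independent of $\mu$, and supported in a compact subset of $\cU_{2q}$, on which $r$ and $|\nabla\psi|$ are bounded from below. Write $\vv_\mu=\vV[\phi_\mu]$. From (\ref{defV}) and (\ref{curlV}), we get, for some coefficients $a_1$ and $a_2$,
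\begin{align}
\cH\phi_\mu&=a\sin(\mu\psi)+\mu^{-1}a_1\cos(\mu\psi)+\mu^{-2}a_2\sin(\mu\psi),\label{e1}\\
\vv_\mu&=\mu^{-1}a\,|\vb_m|^{-2}\cos(\mu\psi)\,\vb_m+O(\mu^{-2}),\label{e2}\\
\nabla\wedge\vv_\mu&=r^2a\sin(\mu\psi)\,\nabla\varphi+O(\mu^{-1}).\label{e3}
\end{align}
On this compact set, $e^{i\mu\psi}$ tends weakly to $0$. As $\|\nabla\vv_\mu\|_2=\|\nabla\wedge\vv_\mu\|_2$, this gives (i).

Write $\vg_\mu\approx\vg_\mu'$ when $\|\vg_\mu-\vg_\mu'\|_*\to0$. By Rellich's theorem, the product of a vector coefficient with $\sin(\mu\psi)$ or $\cos(2\mu\psi)$ is $\approx0$. By the Leibniz rule, it follows that, for any scalar coefficient $\sigma$,
\begin{equation}\label{rules}\mu\,\sigma\cos(\mu\psi)\nabla\psi\approx0,\qquad\mu\,\sigma\cos(\mu\psi)\,\vb_m\approx\nabla\wedge\big(\sigma\sin(\mu\psi)\nabla\varphi\big).\end{equation}
Lemma \ref{identity}, (\ref{e1}) and (\ref{rules}) give
$$\nu^{-1}\cL\vv_\mu\approx q\mu^2a\sin(\mu\psi)\nabla\psi\approx q\mu\cos(\mu\psi)\nabla a,$$
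the last two fields differing by a gradient. As $|\vb_m|=|\nabla\psi|/r$, we have $q\nabla a=r^2(T_qa-a)\,\vb_m+a_3\nabla\psi$ for some coefficient $a_3$. By (\ref{rules}) again,
$$\nu^{-1}\cL\vv_\mu\approx\nabla\wedge\big(r^2(T_qa-a)\sin(\mu\psi)\nabla\varphi\big).$$
By (\ref{e3}), $-\Delta\vv_\mu\approx\nabla\wedge(r^2a\sin(\mu\psi)\nabla\varphi)$. Adding the two relations, we obtain (ii).

Since $\vb_m\cdot\nabla\psi=0$ and $\nabla\cdot\vb_m=0$, (\ref{e2}) gives
$$\nu^{-1}\nabla\cdot(\vv_\mu\otimes\vv_\mu)\approx2\cos^2(\mu\psi)\,\vX\approx\vX,$$
which is (iii). Finally, two integrations by parts along $\cC_t$ give
$$H(t)=\frac q4\oint_{\cC_t}a^2\,\frac d{d\tau}\Big(\frac1{|\vb_m|^2}\Big)d\tau=-\frac q2\oint_{\cC_t}\frac a{|\vb_m|^2}\,\frac{da}{d\tau}\,d\tau=\frac12\oint_{\cC_t}r^2a\,(a-T_qa)\,d\tau .$$
Then (\ref{power}) follows from (\ref{coarea}).\Endproof

\section{Solutions of the stationary Navier--Stokes problem.}

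\subsection{Regularization.}

We fix a radial Schwartz function $\Lambda$ with $0\leq\hat\Lambda\leq1$, $\hat\Lambda(\xi)=1$ for $|\xi|\leq\frac12$ and $\hat\Lambda(\xi)=0$ for $|\xi|\geq1$.

\begin{lemma}\label{smooth} Let $\vU$ be a bounded D-solution for the tensor $\mathbb{G}\in L^2$, and let $M=\|\mathbb{G}\|_2+\|\vU\|_\infty\|\nabla\vU\|_2$. Then $\vu=\Lambda*\vU$ is a D-solution for a smooth tensor $\mathbb{F}$, and
$$\|\mathbb{F}\|_{H^k}\leq C_kM,\qquad\|\nabla(\vU-\vu)\|_2\leq2M .$$
\end{lemma}

\Proof We take $\mathbb{F}=\Lambda*\mathbb{G}+\vu\otimes\vu-\Lambda*(\vU\otimes\vU)$. The inequality $\|\Lambda*g-g\|_2\leq C\|\nabla g\|_2$, applied to $\vU$ and to $\vU\otimes\vU$, gives $\|\mathbb{F}\|_2\leq CM$. The spectrum of $\mathbb{F}$ lies in $\{|\xi|\leq2\}$, and the first estimate follows.

The field $\Phi=\vU-\vu$ is divergence-free and belongs to $H^1$. By Plancherel's formula, $\|\Phi\|_2\leq2\|\nabla\Phi\|_2$ and $\|\nabla\Phi\|_2^2\leq\int\nabla\vU:\nabla\Phi\,dx$. Since $(\vU\cdot\nabla)\vU\in L^2$, we may test the equation for $\vU$ against $\Phi$. We get
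$$\|\nabla\Phi\|_2^2\leq\|\mathbb{G}\|_2\|\nabla\Phi\|_2+\|\vU\|_\infty\|\nabla\vU\|_2\|\Phi\|_2\leq2M\|\nabla\Phi\|_2 ,$$
which is the second estimate.\Endproof

\subsection{Proof of Theorem \ref{main}.}

Let $D=\|\nabla\vb\|_2$ and let $K\geq1$. We shall choose $q$, $a$ and $\vw$ in terms of $K$, and then let $\mu$ go to $+\infty$.

By Lemma \ref{ampli}, we may find $q$ and $a$ such that
$$2q\leq q_0,\qquad C_0\sqrt{2q}\,K^2\leq\frac12,\qquad\|ra\|_2=K,\qquad\|r\,T_qa\|_2\leq1 .$$
Let $\nu$, $\vv_\mu$ and $\vX$ be as in Lemma \ref{wkb}. By (\ref{power}), $\|H\|_1\leq K^2$. Theorem \ref{supply}, applied in $\cU_{2q}$, gives an admissible field $\vw$, independent of $\mu$, with $\|\cL\vw+\vX\|_*\leq1$. Note that $\vw\in L^4\cap L^\infty$. We define
$$\vu_\mu=\vb+\vv_\mu+\nu\,\vw,\qquad\vg_\mu=-\Delta\vu_\mu+\nu^{-1}\nabla\cdot(\vu_\mu\otimes\vu_\mu).$$
Expanding, and using (\ref{euler}), we find
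\begin{equation*}\begin{split}\vg_\mu=&\ \nu^{-1}\nabla(|\vb|^2/2)-\Delta\vb+\big(-\Delta\vv_\mu+\nu^{-1}\cL\vv_\mu\big)+\big(\cL\vw+\vX\big)\\
&+\big(\nu^{-1}\nabla\cdot(\vv_\mu\otimes\vv_\mu)-\vX\big)+\nabla\cdot\big(\vv_\mu\otimes\vw+\vw\otimes\vv_\mu+\nu\,\vw\otimes\vw-\nu\nabla\vw\big).\end{split}\end{equation*}
The terms of the second line tend to $0$ for $\|\cdot\|_*$ as $\mu\to+\infty$. By Lemma \ref{wkb}, we have, for all large $\mu$,
$$\|\vg_\mu\|_*\leq D+3,\qquad\|\nabla\vu_\mu\|_2\geq\frac K2-D .$$
Moreover, $\|\vu_\mu\|_\infty$ and $\|\nabla\vu_\mu\|_2$ remain bounded, and $|\vu_\mu|\leq C(1+\rho)^{-\alpha}$. In particular, $\vu_\mu\in L^6$.

We now return to unit viscosity. Let $\ell=\nu^2/K$ and $\vU(x)=\ell\,\nu^{-1}\vu_\mu(\ell x)$. Then
$$-\Delta\vU+\nabla\cdot(\vU\otimes\vU)=\ell^3\nu^{-1}\vg_\mu(\ell\,\cdot).$$
As $\ell^{1/2}\nu^{-1}=K^{-1/2}$, the field $\vU$ is a D-solution for a tensor $\mathbb{G}$, with
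$$\|\mathbb{G}\|_2\leq\frac{D+3}{\sqrt K},\qquad\|\nabla\vU\|_2=\frac{\|\nabla\vu_\mu\|_2}{\sqrt K},\qquad\|\vU\|_\infty=\frac\nu K\,\|\vu_\mu\|_\infty .$$
We fix $\mu$ so large that $\|\vU\|_\infty\|\nabla\vU\|_2\leq K^{-1/2}$. By Lemma \ref{smooth}, $\vu=\Lambda*\vU$ is a smooth axisymmetric D-solution, with $\vu=O(|x|^{-\alpha})$ and
$$\|\mathbb{F}\|_{H^k}\leq\frac{C_k(D+4)}{\sqrt K},\qquad\|\nabla\vu\|_2\geq\frac{\sqrt K}2-\frac{3D+8}{\sqrt K}.$$
These are the required bounds if $K$ was chosen large enough.

It remains to identify the pressure. Let $p'$ be the pressure of $\vu$, and let $p\in L^3+L^2$ be given by the formula of Theorem \ref{main}. Then $\nabla(p'-p)$ is harmonic, and by the equation it is a sum of derivatives of functions in $L^3+L^2$. It is therefore a polynomial, and this polynomial must vanish.\Endproof

\section{Application to the energy balance.}\label{appl}

\subsection{The energy equality and the energy inequality.}

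\begin{corollary} For every $P\in\R$, there exist a smooth tensor $\mathbb{F}\in L^2$ and a smooth D-solution $\vu$ such that $\mathcal{E}(\vu,\mathbb{F})=P$. Thus the energy inequality may be false, and it may be strict.
\end{corollary}

\Proof The case $P=0$ is trivial. Theorem \ref{main} with $\epsilon<1$ gives a pair with $\mathcal{E}(\vu,\mathbb{F})\geq\|\nabla\vu\|_2(\|\nabla\vu\|_2-\|\mathbb{F}\|_2)>0$. The field $-\vu$ is a D-solution for the tensor $\mathbb{F}+2\nabla\vu$, and $\mathcal{E}(-\vu,\mathbb{F}+2\nabla\vu)=-\mathcal{E}(\vu,\mathbb{F})$. Finally, replacing $(\vu,\mathbb{F})$ by $(\ell\,\vu(\ell\,\cdot),\ell^2\,\mathbb{F}(\ell\,\cdot))$ multiplies $\mathcal{E}$ by $\ell$.\Endproof

\subsection{Exterior domains.}

\begin{corollary} Let $L>0$, $\epsilon>0$ and $k\in\mathbb{N}$. There is a smooth D-solution which vanishes on $B(0,L)$ and satisfies $\|\mathbb{F}\|_{H^k}\leq\epsilon$ and $\|\nabla\vu\|_2\geq1/\epsilon$. In particular, (\ref{apriori}) fails, with any constant, outside any bounded obstacle with the no-slip condition.
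\end{corollary}

\Proof Let $\vu=\Lambda*\vU$ be the solution constructed for $\epsilon/2$, and let $\vu^y=\vu(\cdot+y)$. As $|y|\to+\infty$, $\vu^y$ tends to $0$ locally uniformly, with all its derivatives. So does its vector potential ${\bf A}^y(x)=\int_0^1t\,\vu^y(tx)\wedge x\,dt$. Let $\sigma\in\mathcal{D}(\R^3)$ be equal to $1$ on $B(0,L)$. The field $\tilde\vu=\vu^y-\nabla\wedge(\sigma{\bf A}^y)$ vanishes on $B(0,L)$. It is a D-solution for the tensor
$$\mathbb{F}(\cdot+y)-\nabla(\tilde\vu-\vu^y)+\tilde\vu\otimes\tilde\vu-\vu^y\otimes\vu^y .$$
The corrections have a fixed compact support and tend to $0$ with all their derivatives. We take $|y|$ large.\Endproof

\subsection{The Cauchy problem in $L^2_{w_\gamma}$.}

Let $\mathbb{F}\in L^2(\R^3)$ be independent of time. For a Leray solution with initial value in $L^2$, the energy inequality gives
$$\limsup_{T\to+\infty}\frac1T\int_0^T\|\nabla\vu(t,\cdot)\|_2^2\,dt\leq\|\mathbb{F}\|_2^2 .$$
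No such bound holds in the weighted class of \cite{FL20}, even for the dissipation in a fixed ball :

\begin{corollary} Let $1.98<\gamma\leq2$ and $\epsilon>0$. There exist $R>0$, a time-independent tensor with $\|\mathbb{F}\|_2\leq\epsilon$, and a smooth global solution $\vu\in L^\infty((0,+\infty),L^2_{w_\gamma})$ of the Navier--Stokes equations with force $\nabla\cdot\mathbb{F}$ such that :
\begin{itemize}
\item[$\bullet$] $\nabla\vu\in L^2((0,T),L^2)$ for every $T>0$, and the pressure is given by the Riesz transforms
\item[$\bullet$] for every $T>0$, $\displaystyle\ \frac1T\int_0^T\int_{|x|<R}|\nabla\vu|^2\,dx\,dt\geq\frac1\epsilon$.
\end{itemize}
\end{corollary}

\Proof We may assume that $\epsilon<1$. The stationary solution of Theorem \ref{main} belongs to $L^2_{w_\gamma}$, since $\gamma+2\alpha>3$. Its Dirichlet integral is at least $\epsilon^{-2}$, and we take $R$ large.\Endproof

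\end{document}
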